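\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\tG}{\widetilde\Gamma}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

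\title{On the growth of volumes of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply the Schwarz lemma to the Galois conjugates of a lattice in $PU(n,1)$ to prove that the normalized volume of a compact complex hyperbolic $n$--manifold, arithmetic or not, grows at least exponentially with $n$. We also show that such a manifold can have the Betti numbers of projective space only if $n$ is $2$ or $4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\B^n$, $n\ge 2$, be the unit ball of $\C^n$ with its invariant metric of holomorphic sectional curvature $-1$. A \emph{compact complex hyperbolic $n$--manifold} is a quotient $X=\Gamma\backslash\B^n$, where $\Gamma$ is a torsion-free cocompact lattice in $PU(n,1)$. To compare different dimensions, one divides by the volume of the compact dual $\C\PP^n$. The resulting \emph{normalized volume} is
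\begin{equation}\label{nu}
\nu(X):=\frac{n!}{(4\pi)^n}\Vol[X]=\frac{(-1)^n\chi(X)}{n+1}=(-1)^n\chi(\mathcal O_X),
\end{equation}
where the last two equalities are Hirzebruch proportionality. In particular $\nu(X)\ge1$.

Adeboye and Wei \cite{AW1} turned H.~C.~Wang's quantitative Kazhdan--Margulis theorem into an explicit lower bound for the volume of a real hyperbolic orbifold. The method was later carried over to the ball \cite{AW2} and to all irreducible symmetric spaces of noncompact type \cite{AWW}. Bounds of this kind decay rapidly with the dimension, whereas the smallest volume is expected to grow; see Belolipetsky \cite{Be2}. For arithmetic lattices, growth follows from the work of Borel and Prasad \cite{BP}. In view of the arithmeticity theorems of Margulis, Corlette and Gromov--Schoen, this leaves two families of simple groups, $SO_o(n,1)$ and $PU(n,1)$. For closed manifolds in either family, we know of no earlier lower bound on the normalized volume that tends to infinity.

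This paper proves such a bound for $PU(n,1)$. Instead of fitting a ball inside $X$, we look for a characteristic number of $X$ that is a positive integer, although its integrand is exponentially smaller than the volume form. When $\Gamma$ is not arithmetic, a Galois conjugate of $\Gamma$ supplies a holomorphic map from $\B^n$ to a domain of matrices. The number we need is a Chern number of the tautological bundle, pulled back by this map. Our main result is as follows.

\begin{theorem}\label{Bound}
Every compact complex hyperbolic $n$--manifold $X$ satisfies
\[
\nu(X)\ \ge\ \mathcal B(n):=\frac1{n+1}\Big(\frac87\Big)^{n/4}.
\]
Equivalently, $|\chi(X)|\ge (8/7)^{n/4}$.
\end{theorem}

\begin{remark}
We have not optimized the base, and $\mathcal B(n)$ exceeds $1$ only for $n>150$. When $\Gamma$ has a nontrivial Galois conjugate of signature $(n,1)$, the proof gives $|\chi(X)|\ge2^n$. Orbifolds and real hyperbolic manifolds are not covered; see Section~\ref{comparisons}.
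\end{remark}

The same Chern numbers settle, in all dimensions at once, which ball quotients can be fake projective spaces.

\begin{theorem}\label{Fake}
A compact complex hyperbolic $n$--manifold with the Betti numbers of $\C\PP^n$ is arithmetic. Consequently $n=2$ or $n=4$.
\end{theorem}

The second sentence follows from the first by the theorem of Prasad and Yeung \cite{PY} on arithmetic fake projective spaces. For $n=2$ the first sentence is due to Klingler \cite{Kl} and Yeung \cite{Ye}, and the idea of testing a Galois conjugate against the intersection theory of $X$ comes from their work. Conjugate Hodge bundles were also used by Kappes and M\"oller \cite{KM} to separate commensurability classes, and by Hu and Zhang \cite{HZ} to count totally geodesic submanifolds.

Section~\ref{canmet} sets up the canonical metrics and an integrality lemma. Section~\ref{galois} recalls what is known about Galois conjugates and constructs the holomorphic map. In Section~\ref{curv} we estimate the Chern forms that it induces. Both theorems are proved in Section~\ref{last}, and Section~\ref{comparisons} compares them with other volume bounds.

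\bigskip

Theorem~\ref{Bound} has two immediate consequences. The first is a form of Wang's finiteness theorem \cite{Wa} in which the dimension is allowed to vary.

\begin{corollary}\label{cor1}
For each $N$ there are, up to isometry, only finitely many compact complex hyperbolic manifolds, of all dimensions $n\ge2$ together, with $|\chi(\mathcal O_X)|\le N$.
\end{corollary}

The second says that these manifolds are topologically complicated.

\begin{corollary}\label{cor2}
The middle Betti number of a compact complex hyperbolic $n$--manifold is at least $\mathcal B(n)$.
\end{corollary}

\section{The Canonical Metric of the Ball}\label{canmet}

Let $V=\C^{n+1}$ and let $p,q\ge1$ satisfy $p+q=n+1$. Denote by $D_{p,q}$ the set of $p$--planes in $V$ on which the form
\[
|x_1|^2+\dots+|x_p|^2-|x_{p+1}|^2-\dots-|x_{n+1}|^2
\]
is positive definite. These planes are the graphs of the $q$-by-$p$ matrices $Z=(Z_{ca})$ of operator norm less than $1$, and $SU(p,q)$ permutes them transitively. The tautological bundle of $D_{p,q}$ has an invariant metric with Gram matrix $I-Z^*Z$. Its curvature matrix at $Z=0$ is
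\begin{equation}\label{Theta}
\Theta_{ab}=\sum_{c=1}^q dZ_{ca}\wedge d\overline{Z}_{cb},\qquad 1\le a,b\le p.
\end{equation}

The ball is $D_{1,n}$. Let $L$ be its tautological line bundle and $\omega$ the first Chern form of $L$. At the origin,
\[
\omega=\frac{i}{2\pi}\sum_{j=1}^n dz_j\wedge d\bar z_j ,
\]
and we measure covectors there by declaring the $dz_j$ orthonormal. The K\"ahler form of holomorphic sectional curvature $-1$ is $4\pi\omega$, so
\[
\nu(X)=\int_X\omega^n .
\]
The canonical bundle of $X$ is ample, and hence $X$ is projective.

Let $\tG$ be the preimage of $\Gamma$ in $SU(n,1)$. It is an extension of $\Gamma$ by the central group $\mu_{n+1}$ of scalar matrices. The extension need not split, and then $L$ does not descend to $X$. We allow for this as follows.

\begin{definition}
A \emph{twisted bundle} is a holomorphic vector bundle on $\B^n$ with an action of $\tG$, covering the action on $\B^n$, in which $\mu_{n+1}$ acts by a character.
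\end{definition}

A twisted bundle has invariant connections. Their Chern forms descend to $X$ and define classes in $H^*(X;\mathbb R)$ that obey the usual rules. The next lemma shows that twisting costs only one factor of $n+1$.

\begin{lemma}\label{integer}
Let $A_1,\dots,A_s$ be twisted bundles whose ranks $r_1,\dots,r_s$ have sum $n$. Then
\[
(n+1)\int_X c_{r_1}(A_1)\cdots c_{r_s}(A_s)\in\Z .
\]
\end{lemma}

\begin{proof}
Let $A$ be any twisted bundle, and choose $j\ge1$ such that $\zeta\in\mu_{n+1}$ acts on $A$ by $\zeta^{-j}$. Regard $V$ as a flat twisted bundle. Let $\psi^jV$ be its $j$th Adams operation, that is, the $j$th Newton polynomial evaluated on the exterior powers of $V$. This is an integer combination of flat twisted bundles on which $\zeta$ acts by $\zeta^j$, and $\ch(\psi^jV)=n+1$. Thus $A\otimes\psi^jV$ is an integer combination of bundles that descend to $X$. By Hirzebruch--Riemann--Roch,
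\begin{equation}\label{HRR}
(n+1)\int_X\ch(A)\Td(X)\in\Z .
\end{equation}
By linearity, \eqref{HRR} holds for every integer combination of twisted bundles. Apply it to
\[
\bigotimes_{i=1}^s\ \sum_{m=0}^{r_i}(-1)^m\Lambda^mA_i^* .
\]
The Chern character of the $i$th factor is $c_{r_i}(A_i)$ plus terms of higher degree. The Chern character of the product is therefore the top-degree class in the statement.
\end{proof}

\section{Galois Conjugates of Lattices in $PU(n,1)$}\label{galois}

Let $\rho\colon\tG\to SL(V)$ be the inclusion. For $\sigma\in\Aut(\C)$, the \emph{Galois conjugate} $\rho^\sigma$ is obtained by applying $\sigma$ to the matrix entries. It sends $\mu_{n+1}$ to scalars and induces a faithful representation of $\Gamma$ in $PGL(V)$. Its image is Zariski dense, by the Borel density theorem. We need two known results.

\begin{theorem}[Weil, Simpson]\label{VHS}
For every $\sigma$, the representation $\rho^\sigma$ underlies a polarized complex variation of Hodge structure. That is, there are a $\rho^\sigma$--invariant nondegenerate Hermitian form $h$ on $V$ and a $\rho^\sigma$--equivariant filtration
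\[
\B^n\times V=\cF^0\supsetneq\cF^1\supseteq\dots\supseteq\cF^w\supsetneq\cF^{w+1}=0
\]
by holomorphic subbundles, such that $d\cF^j\subset\cF^{j-1}\otimes\Omega^1$ and $(-1)^{w-j}h$ is positive definite on $\cF^j\cap(\cF^{j+1})^\perp$.
\end{theorem}

To match this with the literature, choose a torsion-free normal subgroup $\Gamma_1$ of finite index in $\tG$. Then $H^1(\Gamma_1,\Ad\rho)=0$ by Weil \cite{We}, and this vanishing is preserved by $\sigma$. So $\rho^\sigma|_{\Gamma_1}$ is rigid in $SL(V)$, and \cite[Lemma 4.5]{Si} gives a variation on $\Gamma_1\backslash\B^n$. On an irreducible local system the filtration is unique up to renumbering \cite[1.13]{De}, and $h$ is unique up to a positive scalar. Both are therefore preserved by all of $\tG$.

\begin{theorem}\label{nonarith}
If $\Gamma$ is not arithmetic, there is $\sigma\in\Aut(\C)$ such that $\rho^\sigma(\tG)$ is not relatively compact and the functions $\tr\Ad\rho^\sigma$ and $\tr\Ad\rho$ are different.
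\end{theorem}

Indeed, the numbers $\tr\Ad\rho(\gamma)$ are integers of a totally real number field. This rests on a theorem of Esnault and Groechenig \cite{EG}; see \cite[Theorem 1.3.1]{BU} and \cite[Theorem 1.3]{BFMS}. Theorem~\ref{nonarith} is then the Mostow--Vinberg arithmeticity criterion \cite[12.2.8]{DM}.

\bigskip

The next proposition is our source of nonvanishing. It is a statement of Ax--Schanuel type, in the spirit of \cite{BT2} and \cite{BCFN}, and we give a direct proof.

Let $G=PGL(V)$, and let $\tau\colon\Gamma\to G$ be faithful with Zariski dense image. Let $\mathcal G$ be a Grassmannian of $V$ or of $V^*$, and form the flat bundle
\[
\mathcal G_\tau:=\Gamma\backslash(\B^n\times\mathcal G)\longrightarrow X .
\]
It is a projective manifold. Write $\delta$ for the projection to $\mathcal G$, which is defined locally on $\mathcal G_\tau$.

\begin{prop}\label{trans}
Let $Y\subset\mathcal G_\tau$ be an irreducible closed subvariety that maps onto $X$. At a general point of $Y$, the differential of $\delta|_Y$ has rank $\min(\dim Y,\dim\mathcal G)$.
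\end{prop}

\begin{proof}
Let $Y_0$ be the Zariski open set of smooth points of $Y$ where the rank takes its largest value $s$. We assume $s<\dim\mathcal G$ and prove that $s=\dim Y$. On the universal cover we have an equivariant map $\delta\colon\widetilde Y_0\to\mathcal G$ of constant rank $s$. Since $Y_0\to X$ is dominant, the image of $\pi_1(Y_0)$ has finite index in $\Gamma$, and so is Zariski dense in $G$.

\emph{Step 1: jets.} An element $\xi$ of the Lie algebra $\mathfrak g$ is a vector field on $\mathcal G$. It defines a holomorphic section $\xi^\perp$ of the normal bundle $\delta^*T\mathcal G/\im d\delta$. The elements with $\xi^\perp=0$ form a $\pi_1(Y_0)$--invariant subspace of $\mathfrak g$. This subspace is proper, because $G$ acts transitively and $s<\dim\mathcal G$. Since $\mathfrak g$ is simple, it is zero.

Let $J_j$ be the variety of $j$--jets of $s$--dimensional submanifolds of $\mathcal G$. Let $\delta_j\colon\widetilde Y_0\to J_j$ send a point to the jet of the local image of $\delta$. Then $\ker d\delta_j=\ker d\delta$. Put
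\[
\mathfrak s_j(y):=\{\xi\in\mathfrak g:\ \xi\cdot\delta_j(y)\in\im d_y\delta_j\}.
\]
If the local image is written as a graph, the flow of $\xi$ changes the graphing function, to first order, by $\xi^\perp$. So $\xi\in\mathfrak s_j(y)$ exactly when the $j$--jet of $\xi^\perp$ vanishes at $y$. By analytic continuation, the decreasing sequence $\mathfrak s_j(y)$ has zero intersection. Fix $j$ such that $\mathfrak s_j(y)=0$ for some $y$. The same then holds for all $y$ in an open set.

\emph{Step 2: first integrals.} Consider the flat principal bundle $P:=\pi_1(Y_0)\backslash(\widetilde Y_0\times G)$ over $Y_0$, and the $G$--equivariant maps
\[
\Psi_j\colon P\to J_j,\qquad \Psi_j(y,g)=g^{-1}\delta_j(y).
\]
The bundle $P$ and its connection are pulled back from $X$, so they are algebraic by GAGA. The map $\Psi_0$ is algebraic because $Y$ is. The map $\Psi_j$ is algebraic because it is computed by differentiating $\Psi_0$ along horizontal vector fields.

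Where $\mathfrak s_j(y)=0$, the rank of $\Psi_j$ is $s+\dim G$. The Zariski closure of its image is thus an irreducible $G$--variety in which every orbit has codimension at least $s$. By Rosenlicht's theorem \cite{Ro}, the transcendence degree of the field of invariant rational functions equals the codimension of a general orbit. Pulling back $s$ independent invariants gives a dominant rational map $\phi\colon Y_0\dashrightarrow\C^s$ that factors locally through $\delta_j$. On a dense Zariski open set $Y_1\subset Y_0$, the map $\phi$ is a submersion. Comparing ranks, we get $\ker d\phi=\ker d\delta_j$ on $Y_1$.

\emph{Step 3: the fibers are points.} Choose $y$ above $Y_1$ with $\mathfrak s_j(y)=0$. Let $C$ be the connected component of the fiber of $\phi|_{Y_1}$ that passes through the image of $y$. It is a smooth quasi-projective variety of dimension $\dim Y-s$, along which $\delta_j$ is locally constant. Hence the image of $\pi_1(C)$ in $G$ fixes $\delta_j(y)$. The stabilizer of $\delta_j(y)$ is an algebraic group with zero Lie algebra, so it is finite.

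As $\tau$ is faithful and $\Gamma$ is torsion-free, $\pi_1(C)\to\Gamma$ is trivial. So $C$ lifts to $\B^n\times\mathcal G$. The first component of the lift is constant, because bounded holomorphic functions on $C$ are constant. The second component is $\delta$, which is also constant. Therefore $C$ is a point, and $s=\dim Y$.
\end{proof}

We can now construct the map on which the rest of the paper depends. For $n=2$, the restriction on Hodge types in its proof goes back to Langer and Simpson \cite{LS}.

\begin{prop}\label{period}
Suppose that $\Gamma$ is not arithmetic. Then there are integers $1\le p\le q$ with $p+q=n+1$, a representation $\rho'\colon\tG\to SU(p,q)$, and a $\rho'$--equivariant holomorphic map
\[
f\colon\B^n\to D_{p,q},
\]
with the following properties. The representation $\rho'$ sends $\mu_{n+1}$ to scalars. The induced homomorphism $\Gamma\to PGL(V)$ is faithful, has Zariski dense image, and is not conjugate to the one induced by $\rho$.
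\end{prop}

\begin{proof}
Take $\sigma$ as in Theorem~\ref{nonarith} and apply Theorem~\ref{VHS}. Since $\rho^\sigma$ is not unitary, $w\ge1$. Suppose $w\ge2$, so that $\cF^{w-1}$ has rank at most $n$. Let $Y=\PP(\cF^w)$, inside the flat bundle with fiber $\PP(V)$. At a point $(x,\ell)$ of $Y$, the inclusion $d\cF^w\subset\cF^{w-1}\otimes\Omega^1$ shows that
\[
\im d\delta\subset\Hom(\ell,\cF^{w-1}_x/\ell),
\]
a space of dimension at most $n-1$. But $\dim Y\ge n=\dim\PP(V)$, which contradicts Proposition~\ref{trans}.

So $w=1$. The form $h$ is positive on $\cF^1$ and negative on its orthogonal complement. In a suitable basis, $\rho':=\rho^\sigma$ and $f(x):=\cF^1_x$ are as required, with $p$ the rank of $\cF^1$. If $p>q$, replace $\rho^\sigma$ by its dual, $\cF^1$ by its annihilator, and $h$ by the negative of the dual form. This exchanges $p$ and $q$ and does not change the adjoint traces.
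\end{proof}

\section{The Curvature of the Conjugate Bundle}\label{curv}

Throughout this section $\Gamma$ is not arithmetic and $f$ is the map of Proposition~\ref{period}. Let $\cE$ be the pullback by $f$ of the tautological bundle. It is a twisted bundle of rank $p$ with an invariant metric, and $c_j(\cE)$ denotes its Chern forms.

To compute at a point $x$, we move $x$ and $f(x)$ to the origins of their domains, using $SU(n,1)$ and $SU(p,q)$. Define linear maps
\[
\beta_a\colon\C^q\to T^*_0\B^n,\qquad \beta_av:=\sum_{c=1}^q v_c\,f^*dZ_{ca},\qquad 1\le a\le p .
\]
For unit vectors $u\in\C^n$, $e\in\C^p$ and $v\in\C^q$, the function $\zeta\mapsto v^Tf(\zeta u)e$ maps the unit disc to itself and fixes $0$. The Schwarz lemma gives
\begin{equation}\label{schwarz}
\Big\|\sum_{a=1}^p e_a\beta_a\Big\|\le1\qquad\text{whenever } |e|=1 .
\end{equation}

Below, $v,v_1,v_2,\dots$ are independent standard complex Gaussian vectors in $\C^q$, whose coordinates have mean square $1$, and $\EE$ denotes expectation.

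\begin{lemma}\label{wick}
Let $k\ge1$ and $kp\le n$. At each point,
\begin{equation}\label{form}
c_p(\cE)^k\wedge\omega^{n-kp}
=\frac{(n-kp)!}{n!}\;\EE\,\Big|\bigwedge_{i=1}^k\bigwedge_{a=1}^p\beta_av_i\Big|^2\;\omega^n .
\end{equation}
This form is not identically zero.
\end{lemma}

\begin{proof}
Write $\theta_{ca}=f^*dZ_{ca}$. Wick's formula gives
\[
\EE\prod_{a=1}^p\beta_av\wedge\overline{\beta_av}
=\sum_{\pi\in S_p}\ \sum_{c_1,\dots,c_p}\ \prod_{a=1}^p\theta_{c_aa}\wedge\overline\theta_{c_{\pi(a)}a}.
\]
Moving the $a$th conjugated factor to position $\pi(a)$, for every $a$, introduces the sign of $\pi$. By \eqref{Theta}, the right side is then $\det(f^*\Theta_{ab})$. Hence
\[
c_p(\cE)=\EE\prod_{a=1}^p\frac i{2\pi}\,\beta_av\wedge\overline{\beta_av}.
\]
For any $(1,0)$--covectors $\alpha_1,\dots,\alpha_m$ we have
\[
\prod_{j=1}^m\frac i{2\pi}\,\alpha_j\wedge\bar\alpha_j\ \wedge\ \omega^{n-m}
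=\frac{(n-m)!}{n!}\,|\alpha_1\wedge\dots\wedge\alpha_m|^2\,\omega^n .
\]
Together with the independence of the $v_i$, this proves \eqref{form}.

For the last claim, let $\cE^\circ_x\subset V^*$ be the annihilator of $\cE_x$. It has dimension $q$, and $k\le n/p\le q$. Let $\mathcal G$ be the Grassmannian of $k$--planes in $V^*$, and let $Y$ be the variety of pairs $(x,W)$ with $W\subset\cE_x^\circ$. Then
\[
\dim Y=n+k(q-k)\ \ge\ kp+k(q-k)=\dim\mathcal G .
\]
By Proposition~\ref{trans}, $d\delta$ maps onto $\Hom(W,V^*/W)$ at some point $(x,W)$. The quotient map to $\Hom(W,V^*/\cE_x^\circ)$ kills the directions along the fiber of $Y\to X$. So we obtain a surjection $T_xX\to\Hom(W,V^*/\cE^\circ_x)$.

The annihilator of the graph of $Z$ consists of the vectors $(-Z^Tv,v)$. Hence, up to sign, the $kp$ components of this surjection are the covectors $\beta_av_i$, where $v_1,\dots,v_k$ is a basis of $W$. They are therefore linearly independent, and the expectation in \eqref{form} is positive at $x$.
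\end{proof}

Used naively, \eqref{schwarz} gives no saving in \eqref{form}. The saving comes from the fact that, when $p\ge2$ and the target is small, the maps $\sum e_a\beta_a$ cannot all be close to isometries. We detect this with a fourth moment, as in Royden's proof of the Schwarz lemma \cite{Roy}.

\begin{lemma}\label{moment}
Let $\beta_1,\dots,\beta_p$ be any linear maps from $\C^q$ to a Hermitian space of dimension $m$ that satisfy \eqref{schwarz}. Put
\[
b(m):=\frac{p+1}{p}\cdot\frac{mq}{m+q}.
\]
Then
\[
\EE\,|\beta_1v\wedge\dots\wedge\beta_pv|^2\le\prod_{j=0}^{p-1}\big(b(m)+j\big).
\]
\end{lemma}

\begin{proof}
Let $S=\sum_a\tr\beta_a^*\beta_a$ and $\beta_e=\sum_a e_a\beta_a$. For $|e|=1$, condition \eqref{schwarz} implies $\tr(\beta_e\beta_e^*)^2\le\tr\beta_e\beta_e^*$. Average this inequality over the unit sphere of $\C^p$. The average of $e_a\bar e_be_c\bar e_d$ is $(\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{bc})/(p(p+1))$, so
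\[
\tr\Big(\sum_a\beta_a\beta_a^*\Big)^2+\tr\Big(\sum_a\beta_a^*\beta_a\Big)^2\le(p+1)S .
\]
By Cauchy--Schwarz, the left side is at least $S^2/m+S^2/q$. Hence $S\le p\,b(m)$.

Let $M=\frac1p\sum_a\beta_a^*\beta_a$. Then $0\le M\le I$, and so $\tr M^j\le\tr M\le b(m)$ for all $j\ge1$. By Hadamard's inequality and the inequality of the means,
\[
|\beta_1v\wedge\dots\wedge\beta_pv|^2\le\prod_a|\beta_av|^2\le\langle Mv,v\rangle^p .
\]
Finally, for small $t$,
\[
\EE\,e^{t\langle Mv,v\rangle}=\det(I-tM)^{-1}=\exp\sum_{j\ge1}\frac{t^j}{j}\tr M^j .
\]
The Taylor coefficients of this function are at most those of $(1-t)^{-b(m)}$. Comparing the coefficients of $t^p$ completes the proof.
\end{proof}

The next two propositions treat the cases $p\ge2$ and $p=1$ in turn.

\begin{prop}\label{plarge}
Suppose $p\ge2$.
\begin{enumerate}
\item For every $n$, we have $0<\int_Xc_p(\cE)\wedge\omega^{n-p}<\nu(X)$.
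\item If $n\ge100$ and $k=\lfloor n/(4p)\rfloor+1$, then $kp\le n$ and
\[
0<\int_Xc_p(\cE)^k\wedge\omega^{n-kp}\le\Big(\frac78\Big)^{n/4}\nu(X).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The lower bounds come from Lemma~\ref{wick}. For the upper bounds, let $kp\le n$ and put $m_i=n-ip$. We estimate the expectation in \eqref{form} one vector at a time.

Fix $v_1,\dots,v_i$ such that the $ip$ covectors they define are independent; otherwise the whole product vanishes. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of their span, a space of dimension $m_i$. Wedging with the next $p$ covectors multiplies the squared norm by $|\Pi\beta_1v_{i+1}\wedge\dots\wedge\Pi\beta_pv_{i+1}|^2$. The maps $\Pi\beta_a$ still satisfy \eqref{schwarz}, so Lemma~\ref{moment} applies to them. We obtain
\begin{equation}\label{product}
c_p(\cE)^k\wedge\omega^{n-kp}\ \le\ \prod_{i=0}^{k-1}\prod_{j=0}^{p-1}\frac{b(m_i)+j}{m_i-p+1+j}\ \cdot\ \omega^n ,
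\end{equation}
since the denominators multiply to $n!/(n-kp)!$.

Take $k=1$. Then $m_0-p+1=q$. The inequality $b(n)<q$ is equivalent to $n<pq$, which holds because $p,q\ge2$. This proves (1).

Now take $n$ and $k$ as in (2). Since $p\le(n+1)/2$, we have $n/4<kp\le n$. Also $m_i\ge3n/4$ for $i<k$. Put
\[
\kappa(m):=\frac{b(m)+p-1}{m}=\Big(1+\frac1p\Big)\frac q{m+q}+\frac{p-1}m .
\]
If $\kappa(m_i)\le1$, then the fractions in \eqref{product} with index $i$ are nondecreasing in $j$, and so each is at most $\kappa(m_i)$. It therefore suffices to show that $\kappa(m_i)\le7/8$ for $i<k$. Write $t=(p-1)/n$, so that $q=(1-t)n$ and $0<t<1/2$.

If $p>n/4$, then $k=1$. The function $\frac{1-t}{2-t}+t$ is increasing on $[0,1/2]$, so
\[
\kappa(n)\le\frac{1-t}{2-t}+t+\frac1{2p}\le\frac56+\frac1{50}<\frac78 .
\]
If $p\le n/4$, we use that $\kappa$ is decreasing and that $\frac{4-4t}{7-4t}\le\frac47-\frac{12}{49}t$. This gives
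\[
\kappa(m_i)\le\Big(1+\frac1p\Big)\frac{4-4t}{7-4t}+\frac{4t}3
\le\frac47+\frac4{7p}+\frac{11}{10}\cdot\frac{p-1}{n}.
\]
The last expression is convex in $p$. For $n\ge100$ it is less than $0.87$ both at $p=2$ and at $p=n/4$. So it is less than $7/8$ in between.
\end{proof}

\begin{prop}\label{pone}
Suppose $p=1$, and let $\eta=c_1(\cE)=f^*\omega$. Then
\[
\int_X\eta^a\wedge(\omega-\eta)^{n-a}>0\qquad\text{for }0\le a\le n .
\]
\end{prop}

\begin{proof}
Here $f$ maps $\B^n$ to $\B^n$. By \eqref{schwarz}, the eigenvalues $t_1,\dots,t_n$ of $\eta$ with respect to $\omega$ lie in $[0,1]$. Moreover
\[
\eta^a\wedge(\omega-\eta)^{n-a}=\binom na^{-1}\sum_{|I|=a}\ \prod_{i\in I}t_i\prod_{i\notin I}(1-t_i)\ \omega^n .
\]
It is enough to find a point where every $t_i$ lies in $(0,1)$. Lemma~\ref{wick} with $k=n$ shows that $df$ is invertible somewhere, and hence on a dense open set. So it is enough to show that the open set where $\max t_i<1$ is not empty.

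Suppose that it is empty. At each point, normalized as before, there is then a unit vector $u$ with $|df_0(u)|=1$. By the equality case of the Schwarz lemma, the component of $f(\zeta u)$ along $df_0(u)$ equals $\zeta$. The orthogonal component has squared norm less than $1-|\zeta|^2$, so it vanishes by the maximum principle. Thus every point of $\B^n$ lies on a projective line $\ell$ such that $f(\ell\cap\B^n)$ is contained in a projective line. Call such a line \emph{good}.

Let $\mathcal G$ be the Grassmannian of lines in $\PP(V)$, of dimension $2n-2$, and use the flat bundle $\mathcal G_\rho$ of the original representation. The pairs $(x,\ell)$ with $x\in\ell$ form an irreducible subvariety $\PP(TX)\subset\mathcal G_\rho$ of dimension $2n-1$. Goodness of $\ell$ says that the derivatives of $(1,f)$ along $\ell$ at $x$, of all orders, span a space of dimension at most $2$. So the pairs with $\ell$ good form a closed analytic, hence algebraic, subset $\Sigma\subset\PP(TX)$. Some irreducible component $Y$ of $\Sigma$ maps onto $X$.

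Moving $x$ along $\ell$ preserves $\Sigma$ and does not change $\delta$. Hence $d\delta$ has a kernel at a general point of $Y$. By Proposition~\ref{trans} it must have rank $2n-2$ there. So $\dim Y=2n-1$, and every line is good.

This forces $f$ to be projective linear. To see it, choose affine coordinates in which $f(0)=0$ and $df_0=I$. Since $f$ preserves each line through $0$ and $n\ge2$, we can write $f(z)=z/\psi(z)$ near $0$, with $\psi$ holomorphic. For independent $z$ and $u$, the vectors $(\psi(z+\zeta u),z+\zeta u)$ lie in a $2$--dimensional subspace. So $\psi(z+\zeta u)$ is affine in $\zeta$, and therefore $\psi$ is affine.

Thus $f$ is the restriction of an element of $PGL(V)$. By equivariance, this element conjugates $\rho$ to $\rho'$ in $PGL(V)$. That contradicts Proposition~\ref{period}.
\end{proof}

\section{Volumes of Complex Hyperbolic $n$--Manifolds}\label{last}

We first combine the curvature estimates with integrality.

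\begin{prop}\label{numer}
Let $\Gamma$ be non-arithmetic, and let $p$ be as in Proposition~\ref{period}. If $p=1$, then $|\chi(X)|\ge2^n$. If $p\ge2$ and $n\ge100$, then $|\chi(X)|\ge(8/7)^{n/4}$.
\end{prop}

\begin{proof}
Let $p=1$. The forms $\eta$ and $\omega-\eta$ are the Chern forms of the twisted line bundles $\cE$ and $L\otimes\cE^*$. By Lemma~\ref{integer} and Proposition~\ref{pone}, each of the numbers
\[
N_a:=(n+1)\int_X\eta^a\wedge(\omega-\eta)^{n-a}
\]
is a positive integer. Expanding $\omega^n=(\eta+(\omega-\eta))^n$ and using \eqref{nu}, we get
\[
|\chi(X)|=\sum_{a=0}^n\binom naN_a\ge2^n .
\]
For $p\ge2$, Lemma~\ref{integer} and Proposition~\ref{plarge}(2) give
\[
1\le(n+1)\int_Xc_p(\cE)^k\wedge\omega^{n-kp}\le\Big(\frac78\Big)^{n/4}|\chi(X)|. \qedhere
\]
\end{proof}

For arithmetic lattices we use a known estimate. It combines Prasad's volume formula \cite{Pr} with the index bound of \cite{BP}; we state a slightly weakened form of the version in \cite[Sections 2 and 3.3]{Be1}. Let $\mu$ be the Haar measure on $SU(n,1)$ that corresponds to the probability measure on $SU(n+1)$. Then $\nu(X)=(n+1)\,\mu(\tG\backslash SU(n,1))$. Put
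\[
P_n:=\prod_{j=1}^n\frac{j!}{(2\pi)^{j+1}}.
\]

\begin{theorem}[Prasad, Borel--Prasad]\label{BP}
Let $\Lambda$ be an arithmetic lattice in $SU(n,1)$, associated with a totally real field $K$ of degree $d$ and a totally imaginary quadratic extension $K'$. Let $D_K$ be the discriminant of $K$, let $D_{K'/K}$ be the norm of the relative discriminant, and let $h_{K'}$ be the class number of $K'$. Then
\[
\mu(\Lambda\backslash SU(n,1))\ge\frac{D_K^{n(n+2)/2}\,D_{K'/K}^{5/2}}{2\,(n+1)^{3d}\,h_{K'}}\,P_n^{\,d},
\qquad\text{and}\qquad h_{K'}\le100\,D_K^2D_{K'/K}.
\]
\end{theorem}

\bigskip
We are ready for the main result, which we recall.

\medskip
\noindent\textbf{Theorem \ref{Bound}.} \emph{Every compact complex hyperbolic $n$--manifold $X$ satisfies
\[
\nu(X)\ge\mathcal B(n)=\frac1{n+1}\Big(\frac87\Big)^{n/4}.
\]}

\begin{proof}
The inequality $(8/7)^{n/4}\le n+1$ holds at $n=0$ and at $n=100$. By convexity it holds in between. So for $n\le100$ the theorem follows from $\nu(X)\ge1$.

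Let $n\ge100$. If $\Gamma$ is not arithmetic, apply Proposition~\ref{numer}. If $\Gamma$ is arithmetic, Theorem~\ref{BP} gives
\[
\nu(X)\ge\frac1{200}\Big(\frac{P_n}{(n+1)^3}\Big)^d .
\]
Using $j!\ge(j/e)^j$ and comparing a sum with an integral, we find
\[
\log P_n\ge\frac{n^2}2\Big(\log n-\frac12\Big)-\frac{n(n+1)}2\log(2\pi e)-n\log(2\pi)\ge\frac{n^2}2 .
\]
Hence $\nu(X)\ge e^{n^2/3}>\mathcal B(n)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
By \eqref{nu} and Theorem~\ref{Bound}, a bound on $|\chi(\mathcal O_X)|$ bounds both $n$ and $\Vol[X]$. For each $n\ge2$, the group $PU(n,1)$ has only finitely many conjugacy classes of lattices of bounded covolume \cite{Wa}. This proves Corollary~\ref{cor1}.

By the hard Lefschetz theorem, $b_j(X)\le b_n(X)$ whenever $j\equiv n\pmod2$. There are at most $n+1$ such indices $j$ in $[0,2n]$. So $(-1)^n\chi(X)\le(n+1)\,b_n(X)$, that is, $b_n(X)\ge\nu(X)$.
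\end{proof}

When the cohomology of $X$ is as small as possible, the argument works without any restriction on $n$. The factorization of $1+\lambda t^{n+1}$ used below is borrowed from Tango's study of maps from projective spaces to Grassmannians \cite{Ta}.

\begin{proof}[Proof of Theorem \ref{Fake}]
We have $\chi(X)=n+1$. By \eqref{nu}, $n$ is even and $\nu(X)=1$. The real cohomology of $X$ is generated by $[\omega]$. Suppose that $\Gamma$ is not arithmetic. Since $n+1<2^n$, Proposition~\ref{numer} shows that $p\ge2$.

Write $c(\cE)=A([\omega])$ and $c(V/\cE)=B([\omega])$. Here $A(t)=\sum a_jt^j$ and $B(t)=\sum b_jt^j$ are real polynomials with constant term $1$, of degrees at most $p$ and $q$. Lemma~\ref{integer}, applied to $\det\cE$, $\cE$ and $V/\cE$ together with copies of $L$, shows that $a_1$, $a_p$ and $b_q$ are rational. Proposition~\ref{plarge}(1) gives $0<a_p<1$. Also $a_1>0$, because the form $c_1(\cE)$ is semipositive by \eqref{Theta} and $f$ is not constant.

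The bundle $V$ is flat, so $c(\cE)c(V/\cE)=1$. Since $p+q=n+1$, this means that
\[
A(t)B(t)=1+\lambda t^{n+1},\qquad\lambda=a_pb_q\in\Q .
\]
As $A$ is not constant, $\lambda\ne0$. Let $r$ be the real $(n+1)$st root of $\lambda$, which is unique because $n+1$ is odd. Then
\[
A(t)=\prod_{i=1}^p(1+r\zeta_it),\qquad\zeta_i\in\mu_{n+1}.
\]
Since $a_1=r\sum\zeta_i$ is a nonzero rational number, $r$ lies in a cyclotomic field. So $\Q(r)$ is a real Galois extension of $\Q$. Every conjugate of $r$ is then a real $(n+1)$st root of $\lambda$, and hence $r\in\Q$.

Next, $a_p=r^p\prod\zeta_i$ is real and $n+1$ is odd, so $a_p=r^p$. Thus $0<|r|<1$, and the denominator $D$ of $r$ is greater than $1$. Let $k=\lfloor n/p\rfloor$, so that $kp>n/2$. By Lemma~\ref{integer},
\[
(n+1)\,r^{kp}=(n+1)\int_Xc_p(\cE)^k\wedge\omega^{n-kp}\in\Z .
\]
So $D^{kp}$ divides the odd number $n+1$. This is impossible, since it forces $D\ge3$ and then $D^{kp}>3^{n/2}\ge n+1$.

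Hence $\Gamma$ is arithmetic. By \cite[Theorem 2]{PY}, an arithmetic fake $\C\PP^n$ exists only for $n=2$ and $n=4$.
\end{proof}

\section{Volume Bounds}\label{comparisons}

This section places Theorem~\ref{Bound} among the known bounds and records what remains open.

\subsection{Compact Manifolds}
The Gauss--Bonnet bound $\nu(X)\ge1$ is discussed by Hersonsky and Paulin \cite{HP}. It is attained by fake projective planes and by the four-dimensional examples of \cite{PY}. Theorem~\ref{Bound} shows that it is never attained for $n>150$.

\subsection{Cusped Manifolds}
For noncompact ball quotients whose parabolic elements are unipotent, growth follows from the bound of Bakker and Tsimerman \cite{BT1} on the number of cusps. Their argument takes place on the toroidal boundary, so it gives no information about compact quotients.

\subsection{Arithmetic Manifolds}
Theorem~\ref{BP} gives $\nu(X)\ge\exp\big((\tfrac12-o(1))\,n^2\log n\big)$ when $\Gamma$ is arithmetic. One expects the same for every $\Gamma$. Indeed, it is an open problem whether $PU(n,1)$ has any non-arithmetic lattice for large $n$; see \cite{BU}. Our bound is independent of that problem, but it is only exponential. In particular, it does not show that the unnormalized volume $(4\pi)^n\nu(X)/n!$ tends to infinity.

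\subsection{Orbifolds and Real Hyperbolic Manifolds}
If $\Gamma$ has torsion, the Chern numbers in Lemma~\ref{integer} acquire denominators from the isotropy groups, and the proof does not apply. For lattices in $SO_o(n,1)$ there is no Hodge filtration to work with. Growth of the normalized volume remains open for compact orbifolds of both types, and for closed real hyperbolic manifolds.

\end{document}
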